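\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title[Scattering with random dispersion]{On large data scattering for the focusing Schr\"odinger equation with random dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

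\begin{abstract}
The focusing nonlinear Schr\"odinger equation with a power between the mass-critical and energy-critical ones has solitons and solutions that blow up. We add a white noise in time, of arbitrarily small intensity, to the coefficient of the Laplacian. This perturbation conserves the mass. We prove, in every dimension and for every such power, that almost surely a solution scatters if it stays bounded in $H^1$. For a range of powers that includes the cubic equation on $\R^3$ and all intercritical equations in dimensions $d\geq6$, we also prove boundedness. In these cases scattering has probability one for data of any size. The proof starts from the It\=o calculus method that Fraser and Sahlsten used for the Fourier transform of the Brownian graph, and builds from it a bounded submartingale whose drift controls a Strichartz norm.
\end{abstract}

\maketitle

\section{Introduction and results}

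\subsection{Long-time behaviour of Schr\"odinger waves}

Consider the equation
$$i\partial_tu+\Delta u+\mu|u|^{2\sigma}u=0$$
on $\R^d$ with an \textit{intercritical} power, that is,
\begin{equation}\label{eq:inter}
d\sigma>2\quad\text{and}\quad(d-2)\sigma<2.
\end{equation}
The model case is the cubic equation on $\R^3$. A solution \textit{scatters} if it approaches a solution of the linear equation in $H^1$ as $t\to\infty$. In the defocusing case $\mu<0$ all $H^1$ solutions scatter, by work of Ginibre and Velo \cite{GV} and Nakanishi \cite{Na}. In the focusing case $\mu>0$ scattering holds below a threshold set by the ground state, see \cite{DHR} for the cubic equation on $\R^3$. For larger data it fails in two ways: solutions can blow up in finite time \cite{Gl}, and there are solitons $e^{it}Q(x)$, which stay bounded and never disperse. The description of all bounded solutions is the subject of the soliton resolution conjecture, see \cite{Tao}.

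\subsection{The effect of noise}

Whether noise can remove these obstructions is a central question about stochastic dispersive equations. Barbu, R\"ockner and Zhang \cite{BRZ}, Herr, R\"ockner and Zhang \cite{HRZ} and Spitz, Zhang and Zhao \cite{SZZ} showed that a linear multiplicative noise can prevent blow-up and produce scattering. In these results the noise is strong, it does not conserve the mass $\|u\|_2^2$, and the conclusion holds with high probability. A superlinear non-conservative noise can prevent blow-up almost surely \cite{BFMZ}. A random real potential does conserve the mass, but de Bouard and Debussche \cite{dBD05} proved that it can cause blow-up.

Another conservative model, which comes from fibre optics, places the noise in the dispersion:
\begin{equation}\label{eq:nls}
i\,du+\Delta u\circ dX_t+\mu|u|^{2\sigma}u\,dt=0,\qquad X_t:=bt+\eps W_t,\qquad u(0)=u_0.
\end{equation}
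Here $W$ is a real Brownian motion, $b$ is the mean dispersion and $\eps>0$. The equation is understood in the mild form \eqref{eq:mild} below.

Global well-posedness in $L^2$ was proved by de Bouard and Debussche \cite{dBD10} for $\sigma<2/d$, and by Debussche and Tsutsumi \cite{DT} for the quintic equation on $\R$. Pathwise results up to the mass-critical power are due to Chouk and Gubinelli \cite{CG} and Duboscq and R\'eveillac \cite{DR}. Belaouar, de Bouard and Debussche \cite{BdBD} conjectured that the noise moves the critical power from $2/d$ to $4/d$; see also Stewart \cite{St}. An early preprint version of \cite{DR} announced this range by means of Strichartz estimates with improved exponents, but Robert has shown that the exponents cannot be improved (see \cite[Section 1.1]{Ro}).

These works concern bounded time intervals, where $b$ can be removed by Girsanov's theorem. Much less is known as $t\to\infty$. Dumont, Goubet and Mammeri \cite{DGM} proved decay for small data when $d=1$, $b=0$ and the power is large. Formal and numerical studies of the cubic equation on $\R$ predict that random dispersion destroys solitons \cite{ABP,CGM}. We know of no rigorous large data result of this kind, and we formulate the intercritical question as follows. A solution of \eqref{eq:nls} is said to \textit{scatter} if it is global and there is a random $u_+\in H^1$ with
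$$\|u(t)-e^{iX_t\Delta}u_+\|_{H^1}\to0\quad\text{as }t\to\infty.$$

\begin{problem}\label{prob}
Assume \eqref{eq:inter}, let $b\neq0$, and let $\eps>0$ be arbitrarily small.
\begin{itemize}
\item[(a)] Do the solutions of \eqref{eq:nls} that stay bounded in $H^1$ scatter almost surely?
\item[(b)] Does scattering hold almost surely for every $u_0\in H^1$?
\end{itemize}
\end{problem}

From now on $b\neq0$, $\eps>0$, $\mu\in\R$ and $u_0\in H^1(\R^d)$ are arbitrary, and $u$ is the maximal $H^1$ solution, with lifetime $\tau^*$. Our first result answers part (a) in full.

\begin{theorem}\label{thm:bounded}
Let $d\geq1$ and assume \eqref{eq:inter}. Almost surely, if $\sup_{t<\tau^*}\|u(t)\|_{H^1}<\infty$, then $u$ scatters.
\end{theorem}

The second is a global space-time estimate whose constant does not involve $\nabla u_0$, although the equation is mass-supercritical.

\begin{theorem}\label{thm:mass}
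Assume \eqref{eq:inter} and $\sigma<\frac12+\frac2d$. Put $p=2\sigma+2$ and $q=2p/(d\sigma)$. Then
$$\E\int_0^{\tau^*}\|u(t)\|_p^q\,dt\leq C,$$
where $C$ depends only on $d,\sigma,\mu,b,\eps$ and $\|u_0\|_2$.
\end{theorem}

For $d\geq4$ the extra condition on $\sigma$ follows from \eqref{eq:inter}. Without noise the estimate is false, since a soliton makes the integral infinite. Together these two theorems lead to our main result, which concerns part (b).

\begin{theorem}\label{thm:main}
Assume \eqref{eq:inter}, $\sigma<\frac12+\frac2d$ and $\sigma\leq\frac3d$. Then $u$ scatters almost surely. Moreover,
\begin{equation}\label{eq:log}
\E\sup_{t\geq0}\Big|\log\frac{1+\|\nabla u(t)\|_2^2}{1+\|\nabla u_0\|_2^2}\Big|\leq C,
\end{equation}
where $C$ depends only on $d,\sigma,\mu,b,\eps$ and $\|u_0\|_2$.
\end{theorem}

Explicitly, Theorem \ref{thm:main} covers $2<\sigma<\frac52$ for $d=1$, $1<\sigma<\frac32$ for $d=2$, $\frac2d<\sigma\leq\frac3d$ for $d=3,4,5$, and every intercritical power for $d\geq6$. In particular it applies to the focusing cubic equation on $\R^3$. Global existence is not assumed: it comes out of the uniform bound \eqref{eq:log}.

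\subsection{Methods: It\=o calculus and a bounded submartingale}

Our starting point is the idea that Fraser and Sahlsten \cite{FS} used to find the Fourier dimension of the Brownian graph. They estimate the time integral of an oscillating function of a drifted Brownian motion by using It\=o's formula to exchange it for boundary terms and a stochastic integral. For $X_t=t+W_t$ the identity is
\begin{equation}\label{eq:FS}
\Big(i\omega-\frac{\omega^2}2\Big)\int_0^Te^{i\omega X_t}\,dt=e^{i\omega X_T}-1-i\omega\int_0^Te^{i\omega X_t}\,dW_t.
\end{equation}
If we write $u(t)=e^{iX_t\Delta}v(t)$, then $v$ is differentiable in time, and a functional $N(u(t))$ is a superposition of the same oscillations with coefficients depending on $v(t)$. We make the exchange for all $\omega$ at once. It produces boundary terms of the form
$$I_k(u)=\int_0^\infty k(s)\,N(e^{-is\Delta}u)\,ds.$$
If $N$ is the integrand of a Strichartz norm, then $I_k$ is bounded by the linear theory.

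The new difficulty is the motion of $v$, which creates an error that is not small for large data. Three observations deal with it. First, if $k(0)=0$, the second order term in It\=o's formula supplies a positive multiple of $N(u)$, while the weight suppresses the strong interactions near $s=0$. Second, because $d\sigma>2$, the remaining error is superlinear in $a=I_{k'}(u)$, so the drift of $X$ dominates it when $a$ is small. Third, $a$ is also the diffusion coefficient of $I_k(u)$. Passing to $\exp(AI_k(u))$ with $A$ large therefore gains a large multiple of $a^2$, which dominates the error when $a$ is not small. The outcome is a bounded submartingale whose drift controls $N(u)$.

The kinetic energy is treated by the same exchange. Its time derivative is a superposition of the terms $i\omega e^{i\omega X_t}$, and the identity
$$\frac{i\omega}{i\omega-\omega^2/2}=\int_0^\infty2e^{-2s}e^{-i\omega s}\,ds$$
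tells us which weight to use.

These devices have relatives elsewhere. The exchange \eqref{eq:FS} is akin to the It\=o--Tanaka trick of \cite{FGP}. Correcting an energy to remove an oscillating flux is a normal form argument in the spirit of \cite{Sh}. Absorbing a quadratic error by exponentiation is familiar from backward stochastic equations \cite{Ko}.

\subsection{Other powers}

We do not answer Problem \ref{prob}(b) for the larger intercritical powers in dimensions $d\leq5$, and we do not prove the conjecture of \cite{BdBD}. By Theorem \ref{thm:bounded}, what is left of part (b) is the following.

\begin{problem}
For which powers outside the range of Theorem \ref{thm:main} can $\|u(t)\|_{H^1}$ be unbounded with positive probability?
\end{problem}

The proof also needs both $b\neq0$ and $d\sigma>2$, so it does not apply to the cubic equation on $\R$.

\subsection{Organisation of the paper}

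Section \ref{sec:ito} contains the linear estimates, the local theory and the form of It\=o's formula that we use. The three theorems are proved in Section \ref{sec:proof}, where the central step is Proposition \ref{prop:key}.

\section{Dispersive estimates and It\=o calculus}\label{sec:ito}

\subsection{Notation and standard estimates}

Complex conjugation changes $(X,\mu)$ into $(-X,-\mu)$, so we may suppose $b>0$. Replacing $u(t,x)$ by $u(\eps^2b^{-2}t,\eps b^{-1/2}x)$ then gives an equation of the same form with $b=\eps=1$ and a new $\mu$. Thus we assume throughout that
$$X_t=t+W_t.$$
We use the augmented filtration of $W$, and we always assume \eqref{eq:inter}. Write
$$S(s):=e^{is\Delta},\qquad F(z):=|z|^{2\sigma}z,\qquad(f,g):=\mathrm{Re}\int f\cdot\bar g,$$
and
$$\alpha:=d\sigma,\qquad p:=2\sigma+2,\qquad\theta_0:=d\Big(\frac12-\frac1p\Big)=\frac\alpha p,\qquad q:=\frac2{\theta_0}.$$
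Condition \eqref{eq:inter} says that $2<\alpha<p$. Hence $0<\theta_0<1$ and $2<q<p$. We give $W^{1,p}$ the norm $(\|f\|_p^p+\|\nabla f\|_p^p)^{1/p}$.

We use the dispersive, Strichartz and Gagliardo--Nirenberg inequalities in the following forms, see \cite{Caz}:
\begin{align}
\|S(s)f\|_r&\leq C|s|^{-d(1/2-1/r)}\|f\|_{r'},\qquad2\leq r\leq\infty,\label{eq:disp}\\
\int_\R\|S(s)f\|_p^q\,ds&\leq C\|f\|_2^q,\label{eq:str}\\
\|f\|_p&\leq C\|f\|_2^{1-\theta_0}\|\nabla f\|_2^{\theta_0}.\label{eq:gn}
\end{align}
H\"older's inequality gives
\begin{equation}\label{eq:F}
\begin{aligned}
\|F(f)\|_{W^{1,p'}}&\leq C\|f\|_p^{2\sigma}\|f\|_{W^{1,p}},\\
\|F(f)-F(g)\|_{p'}&\leq C(\|f\|_p+\|g\|_p)^{2\sigma}\|f-g\|_p.
\end{aligned}
\end{equation}

For $M\geq1$ let $\Pi_M:=e^{\Delta/M}$. This operator commutes with $S(s)$ and maps $H^{-1}$ into $H^4$. On $L^r$ and $W^{1,r}$, $1\leq r<\infty$, it is a contraction and tends strongly to the identity as $M\to\infty$. We write $u_M:=\Pi_Mu$.

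\subsection{Local solutions}

The mild form of \eqref{eq:nls} is
\begin{equation}\label{eq:mild}
u(t)=S(X_t)u_0+i\mu\int_0^tS(X_t-X_{t'})F(u(t'))\,dt'.
\end{equation}
It can be solved path by path, in the spirit of \cite{CG,DR}.

\begin{lemma}\label{lma:local}
Almost surely \eqref{eq:mild} has a unique maximal solution
$$u\in C([0,\tau^*);H^1)\cap L^q_{\mathrm{loc}}([0,\tau^*);W^{1,p}).$$
The lifetime $\tau^*>0$ is a stopping time, $u$ is adapted, and $\|u(t)\|_2=\|u_0\|_2$. If $\tau^*<\infty$, then $\|u(t)\|_{H^1}\to\infty$ as $t\uparrow\tau^*$. The process $v(t):=S(-X_t)u(t)$ is $C^1$ with values in $H^{-1}$, and
\begin{equation}\label{eq:v}
v'(t)=i\mu S(-X_t)F(u(t)).
\end{equation}
\end{lemma}

\begin{proof}
Brownian local time is jointly continuous \cite[Chapter VI]{RY}, and the laws of $X$ and $W$ are equivalent on bounded intervals. So almost surely, for each $T$, there is $\Lambda_T<\infty$ with
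$$\int_0^Tg(X_t)\,dt\leq\Lambda_T\int_\R g(s)\,ds\quad\text{for all Borel }g\geq0.$$
Let $J=[t_0,t_1]\subset[0,T]$. By \eqref{eq:str}, the map $f\mapsto S(X_t)f$ is bounded from $L^2$ to $L^q(J;L^p)$. By duality and the Christ--Kiselev lemma \cite{CK}, which applies since $q'<q$, the map
$$g\mapsto\int_{t_0}^tS(X_t-X_{t'})g(t')\,dt'$$
is bounded from $L^{q'}(J;L^{p'})$ to $C(J;L^2)\cap L^q(J;L^p)$. Both bounds depend on the path only through $\Lambda_T$.

Kato's contraction argument \cite[Section 4.4]{Caz} now applies. One works in a ball of $L^\infty(J;H^1)\cap L^q(J;W^{1,p})$ with the metric of $L^\infty(J;L^2)\cap L^q(J;L^p)$, where \eqref{eq:F} and H\"older's inequality in time provide the small factor $|J|^{1-2/q}$. This gives uniqueness, and existence for a time depending only on $\Lambda_T$ and $\|u(t_0)\|_{H^1}$. The blow-up alternative follows.

The solution on $[0,t]$ is built by Picard iteration from $X|_{[0,t]}$, which gives the measurability claims. Since $F(u)$ is continuous with values in $L^{p'}\subset H^{-1}$, we obtain \eqref{eq:v}. Finally $\frac d{dt}\|v\|_2^2=2\mu(u,iF(u))=0$.
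\end{proof}

\subsection{It\=o's formula for averages along the free flow}

We will use functionals $N(f)=\|f\|_Y^n$, where $(Y,n)$ is one of
\begin{equation}\label{eq:choices}
(W^{1,p},q),\qquad(L^p,q),\qquad(L^p,p).
\end{equation}
In each case $N$ is $C^1$ on the real Banach space $Y$, and
\begin{equation}\label{eq:DN}
|DN(f)[\varphi]|\leq n\|f\|_Y^{n-1}\|\varphi\|_Y.
\end{equation}
With the convention $N=\infty$ outside $Y$, it is lower semicontinuous on $H^1$. By \eqref{eq:str}, \eqref{eq:gn} and $q<p$, the map $f\mapsto S(\cdot)f$ is bounded from $H^1$ to $L^n(\R;Y)$.

\begin{definition}[Backward average]
For a bounded measurable function $k$ on $[0,\infty)$ and $f\in H^1$, let
$$I_k(f):=\int_0^\infty k(s)N(S(-s)f)\,ds.$$
For $f\in H^4$ let $\dot N(f):=DN(f)[i\Delta f]$.
\end{definition}

By the preceding remarks, $I_k$ is $C^1$ on $H^1$ and may be differentiated under the integral sign.

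\begin{lemma}\label{lma:ito}
Let $k\in C^2[0,\infty)$ with $k,k',k''$ bounded, let $h\geq0$, and put $z(t):=S(-h)u_M(t)$. Then on $[0,\tau^*)$,
\begin{align*}
dI_k(z)={}&\big(k(0)N(z)+I_{k'}(z)\big)(dt+dW_t)+\tfrac12\big(k(0)\dot N(z)+k'(0)N(z)+I_{k''}(z)\big)\,dt\\
&+\mu\Big(\int_0^\infty k(s)\,DN(S(-s)z)\big[iS(-s-h)\Pi_MF(u)\big]\,ds\Big)\,dt.
\end{align*}
\end{lemma}

\begin{proof}
The process $w(t):=S(-h)\Pi_Mv(t)$ is adapted and $C^1$ with values in $H^4$. We have $I_k(z(t))=\psi(t,X_t)$, where
$$\psi(t,\xi):=I_k(S(\xi)w(t))=\int_{-\infty}^\xi k(\xi-s)N(S(s)w(t))\,ds.$$
The function $s\mapsto N(S(s)w(t))$ is integrable and $C^1$. Hence, with $f=S(\xi)w(t)$,
\begin{gather*}
\partial_\xi\psi=k(0)N(f)+I_{k'}(f),\qquad
\partial_\xi^2\psi=k(0)\dot N(f)+k'(0)N(f)+I_{k''}(f),\\
\partial_t\psi=DI_k(f)[S(\xi)w'(t)].
\end{gather*}
These fields are adapted and jointly continuous in $(t,\xi)$. It\=o's formula therefore applies to $\psi(t,X_t)$; this is the It\=o--Wentzell formula for a field with no martingale part \cite[Section 3.3]{Ku}. Substituting \eqref{eq:v} gives the claim.
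\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Preliminaries and overview of the proof}

Theorems \ref{thm:bounded} and \ref{thm:mass} come from one estimate, applied to two different functionals. The following definition lists what that estimate needs.

\begin{definition}[Dispersive pair]\label{def:pair}
Let $N=\|\cdot\|_Y^n$ be as in \eqref{eq:choices}, and let $\cB\subset H^1$ be a closed set invariant under all $S(s)$ and $\Pi_M$. We call $(N,\cB)$ a \textit{dispersive pair} if there are constants $B<\infty$, $\theta\in(0,2)$ and $\nu$ with
\begin{equation}\label{eq:nu}
\max\{\theta/2,\,1-\theta/2\}<\nu<1
\end{equation}
such that
\begin{equation}\label{eq:H1}
\int_\R N(S(s)f)\,ds\leq B\quad\text{for all }f\in\cB,
\end{equation}
and, for all $f,g\in\cB\cap Y$, $s>0$ and $M\geq1$,
\begin{equation}\label{eq:H2}
\big|DN(g)[iS(-s)\Pi_MF(f)]\big|\leq Bs^{-\theta}N(g)^{1-\theta/2}N(f)^\nu.
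\end{equation}
\end{definition}

The constant $B$ is not assumed to be small. In Section \ref{sec:sub} we show that $N(u(t))$ is integrable in time for as long as $u$ stays in $\cB$. We then make two choices.
\begin{itemize}
\item[(1)] In Section \ref{sec:bounded}, $N=\|\cdot\|_{W^{1,p}}^q$ and $\cB$ is a ball of $H^1$. This gives Theorem \ref{thm:bounded}.
\item[(2)] In Section \ref{sec:mass}, $N=\|\cdot\|_p^q$ and $\cB$ is defined by a bound on the mass, so $u$ never leaves it. This gives Theorem \ref{thm:mass}.
\end{itemize}
In Section \ref{sec:energy} we use the second estimate to bound the kinetic energy, which completes the proof of Theorem \ref{thm:main}.

\subsection{The submartingale}\label{sec:sub}

\begin{proposition}\label{prop:key}
Let $(N,\cB)$ be a dispersive pair with $u_0\in\cB$. Let $\tau\leq\tau^*$ be a stopping time, possibly infinite, such that $u(t)\in\cB$ for $t<\tau$. Then
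$$\sup_{h\geq0}\,\E\int_0^\tau N(S(-h)u(t))\,dt\leq C(B,\theta,\nu,\mu).$$
\end{proposition}

We first fix the weight. By \eqref{eq:nu} we can choose $\gamma$, and then $\delta\in(0,\frac12]$, so that
\begin{equation}\label{eq:gamma}
1-\nu<\gamma<\min\{\theta/2,\,1-\theta/2\}\quad\text{and}\quad(1+\delta)\gamma<\theta/2.
\end{equation}
Let $k(s):=1-(1+s)^{-\delta}$. Then
\begin{equation}\label{eq:k}
0\leq k(s)\leq\min\{1,s\},\qquad0<k'\leq k'(0)=\delta,\qquad k''\geq-\tfrac32k'.
\end{equation}

\begin{lemma}\label{lma:holder}
For every measurable $g\geq0$ on $(0,\infty)$,
$$\int_0^\infty k(s)s^{-\theta}g(s)^{1-\theta/2}\,ds\leq C\Big(\int_0^\infty k'g\Big)^\gamma\Big(\int_0^\infty g\Big)^{1-\theta/2-\gamma}.$$
\end{lemma}

\begin{proof}
Apply H\"older's inequality with the exponents $1/\gamma$, $1/(1-\theta/2-\gamma)$ and $2/\theta$. The third factor is a power of
$$\int_0^\infty k(s)^{2/\theta}s^{-2}k'(s)^{-2\gamma/\theta}\,ds.$$
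Near zero the integrand is $O(s^{2/\theta-2})$, which is integrable since $\theta<2$. At infinity it is $O(s^{-2+2(1+\delta)\gamma/\theta})$, which is integrable by \eqref{eq:gamma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
The stopping times
$$\tau\wedge j\wedge\inf\Big\{t<\tau^*:\|u(t)\|_{H^1}+\int_0^tN(u)\,dt'\geq j\Big\},\qquad j\in\N,$$
increase to $\tau$. By monotone convergence we may therefore assume that $\tau<\tau^*$, and that $\tau$ and $\int_0^\tau N(u)\,dt$ are bounded random variables. No constant below depends on these bounds or on $M$.

Put $a_M:=I_{k'}(u_M)$. By \eqref{eq:H1} and \eqref{eq:k}, both $I_k(u_M)$ and $a_M$ lie in $[0,B]$ up to time $\tau$. Define the error
$$\cE_M:=|\mu|\int_0^\infty k(s)\,\big|DN(S(-s)u_M)[iS(-s)\Pi_MF(u)]\big|\,ds.$$
Since $k(0)=0$, Lemma \ref{lma:ito} with $h=0$ and \eqref{eq:k} give
\begin{equation}\label{eq:drift}
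dI_k(u_M)=\beta_M\,dt+a_M\,dW_t,\qquad\beta_M\geq\frac\delta2N(u_M)+\frac14a_M-\cE_M.
\end{equation}

For almost every $t<\tau$ we have $u(t)\in\cB\cap Y$. Applying \eqref{eq:H2}, Lemma \ref{lma:holder}, \eqref{eq:H1} and Young's inequality in turn, we find
$$\cE_M\leq CN(u)^\nu a_M^\gamma\leq\frac\delta4N(u)+C_1a_M^{\gamma/(1-\nu)}.$$
The exponent $\gamma/(1-\nu)$ exceeds $1$ by \eqref{eq:gamma}. So there is $a_0>0$ such that $C_1a^{\gamma/(1-\nu)}\leq a/8$ for $0\leq a\leq a_0$. For $a_0\leq a\leq B$ the same quantity is at most a constant times $a^2$. Hence there is $A\geq1$, depending only on $B,\theta,\nu,\mu$, with
\begin{equation}\label{eq:error}
\cE_M\leq\frac\delta4N(u)+\frac18a_M+\frac A2a_M^2.
\end{equation}

Now let $Z_M:=\exp(AI_k(u_M))$, so that $1\leq Z_M\leq e^{AB}$ up to time $\tau$. It\=o's formula gives
$$dZ_M=AZ_M\Big(\beta_M+\frac A2a_M^2\Big)\,dt+AZ_Ma_M\,dW_t,$$
and by \eqref{eq:drift} and \eqref{eq:error},
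$$\beta_M+\frac A2a_M^2\geq\frac\delta4N(u)+\frac18a_M-|N(u_M)-N(u)|.$$
The stochastic integral has a bounded integrand, so taking expectations yields
$$\E\int_0^\tau\Big(\frac\delta4N(u)+\frac18a_M\Big)\,dt\leq e^{AB}\Big(1+\E\int_0^\tau|N(u_M)-N(u)|\,dt\Big).$$
The last expectation tends to zero by dominated convergence, because $N(u_M)\leq N(u)$ and $N(u_M)\to N(u)$. This proves the case $h=0$. Together with \eqref{eq:error} and $a_M^2\leq Ba_M$, it also shows that
\begin{equation}\label{eq:errorint}
\limsup_{M\to\infty}\E\int_0^\tau\cE_M\,dt\leq C.
\end{equation}

For general $h\geq0$, apply Lemma \ref{lma:ito} to $z=S(-h)u_M$. As $k(s)\leq k(s+h)$, the last term in that lemma is again at most $\cE_M$ in absolute value. By \eqref{eq:k} the other drift terms add up to at least $\frac\delta2N(z)$. Since $I_k(z)$ and $I_{k'}(z)$ lie in $[0,B]$, we obtain
$$\frac\delta2\,\E\int_0^\tau N(S(-h)u_M)\,dt\leq B+\E\int_0^\tau\cE_M\,dt.$$
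We conclude by \eqref{eq:errorint}, the lower semicontinuity of $N$ and Fatou's lemma.
\end{proof}

\subsection{Solutions bounded in $H^1$}\label{sec:bounded}

In this section $N(f):=\|f\|_{W^{1,p}}^q$ and $\cB_L:=\{f:\|f\|_{H^1}\leq L\}$.

\begin{lemma}\label{lma:pair1}
For every $L>0$ the pair $(N,\cB_L)$ is dispersive.
\end{lemma}

\begin{proof}
Condition \eqref{eq:H1} is \eqref{eq:str} applied to $f$ and $\nabla f$. For $f\in\cB_L$ we have $\|f\|_p\leq\min\{CL,N(f)^{1/q}\}$, so \eqref{eq:F} gives
\begin{equation}\label{eq:Fnu}
\|F(f)\|_{W^{1,p'}}\leq C_LN(f)^\nu\quad\text{whenever}\quad\frac1q\leq\nu\leq\frac{2\sigma+1}q=\frac\alpha2-\frac1q.
\end{equation}
Since $\alpha>2$ and $q>2$, we can choose such a $\nu$ with $1-1/q<\nu<1$. Take $\theta=\theta_0=2/q$. Then \eqref{eq:nu} holds, and \eqref{eq:H2} follows from \eqref{eq:DN}, \eqref{eq:disp} with $r=p$, and \eqref{eq:Fnu}.
\end{proof}

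The usual route from a space-time bound to scattering is the dual Strichartz estimate. That route is not available here, because the constants $\Lambda_T$ of Lemma \ref{lma:local} are unbounded as $T\to\infty$. We use instead the Green function of Brownian motion with unit drift: for Borel $g\geq0$,
\begin{equation}\label{eq:green}
\E\int_0^\infty g(X_t)\,dt=\int_\R g(s)\min\{1,e^{2s}\}\,ds\leq\int_\R g(s)\,ds.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Fix an integer $L>\|u_0\|_{H^1}$ and let $\tau_L:=\inf\{t<\tau^*:\|u(t)\|_{H^1}\geq L\}$, with $\inf\emptyset=\infty$. By Lemma \ref{lma:local} we have $\tau_L\leq\tau^*$, and it is enough to prove scattering almost surely on $\Omega_L:=\{\tau_L=\infty\}$.

For $T\in\N$, on the event $\{T<\tau_L\}$, put
$$U_T:=\int_T^{\tau_L}N(u(t))\,dt,\qquad V_T:=\int_T^\infty N\big(S(X_t-X_T)u(T)\big)\,dt.$$
By Proposition \ref{prop:key} and Lemma \ref{lma:pair1}, $U_T\to0$ almost surely on $\Omega_L$. The increments of $X$ after time $T$ are independent of the past, so \eqref{eq:green} and \eqref{eq:str} give
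$$\E\big[V_T\mathbf 1_{\{T<\tau_L\}}\big]\leq CL^q.$$
By Fatou's lemma, $\liminf_TV_T<\infty$ almost surely on $\Omega_L$.

On $\Omega_L$, for $t\geq T$, equation \eqref{eq:v} gives
$$\frac d{dt}\|\Pi_M(v(t)-v(T))\|_{H^1}^2=2\mu\Big(\Pi_M\big(u(t)-S(X_t-X_T)u(T)\big),\,i\Pi_MF(u(t))\Big)_{H^1}.$$
We estimate the right-hand side by pairing $W^{1,p}$ with $W^{1,p'}$, and use \eqref{eq:Fnu} with $\nu=1-1/q$. Integrating, applying H\"older's inequality in time and letting $M\to\infty$, we get
$$\sup_{t\geq T}\|v(t)-v(T)\|_{H^1}^2\leq C_L\big(U_T^{1/q}+V_T^{1/q}\big)U_T^{1-1/q}.$$
Almost surely on $\Omega_L$, the right-hand side tends to zero along a subsequence. Hence $v(t)$ is Cauchy in $H^1$ as $t\to\infty$. If $u_+$ is its limit, then $\|u(t)-S(X_t)u_+\|_{H^1}=\|v(t)-u_+\|_{H^1}\to0$.
\end{proof}

\subsection{Solutions of bounded mass}\label{sec:mass}

From now on $m:=\|u_0\|_2$ and
$$N(f):=\|f\|_p^q,\qquad\cB:=\{f\in H^1:\|f\|_2\leq m\}.$$
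Constants depend only on $d,\sigma,\mu$ and $m$. In terms of $\alpha$, the condition $\sigma<\frac12+\frac2d$ reads $\alpha<2+d/2$.

\begin{lemma}\label{lma:pair2}
If $\alpha<2+d/2$, then the pair $(N,\cB)$ is dispersive.
\end{lemma}

\begin{proof}
Condition \eqref{eq:H1} is \eqref{eq:str}. Note that $\alpha<4$: for $d\leq4$ this follows from the hypothesis, and for $d>4$ from $\alpha<2d/(d-2)$. Also $\theta_0<\alpha/2$ and $\theta_0<d/2$. We can therefore choose $\theta$ with
$$\max\{\theta_0,\alpha-2\}<\theta<\min\{\alpha/2,\,d/2\},$$
and then $0<\theta<2$. Set $\nu:=(\alpha-\theta)/2$. The inequalities $\nu<1$, $\nu>\theta/2$ and $\nu>1-\theta/2$ are equivalent to $\theta>\alpha-2$, $\theta<\alpha/2$ and $\alpha>2$ respectively. So \eqref{eq:nu} holds.

Define $r\in(p,\infty)$ by $\theta=d(\frac12-\frac1r)$, and let $\rho:=(2\sigma+1)r'$. Then $\rho<(p-1)p'=p$, and
$$(2\sigma+1)\,d\Big(\frac12-\frac1\rho\Big)=\alpha-\theta>0,$$
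so $\rho>2$. Interpolating between $L^2$ and $L^p$, we get for $f\in\cB$
\begin{equation}\label{eq:Fr}
\|F(f)\|_{r'}=\|f\|_\rho^{2\sigma+1}\leq C\|f\|_p^{(\alpha-\theta)/\theta_0}=CN(f)^\nu.
\end{equation}

We have $DN(0)=0$. For $g\in\cB\setminus\{0\}$ and $\varphi\in L^p\cap L^r$,
$$DN(g)[\varphi]=q\|g\|_p^{q-p}(F(g),\varphi)=qN(g)^{1-\alpha/2}(F(g),\varphi).$$
Thus \eqref{eq:Fr}, applied to $g$, gives $|DN(g)[\varphi]|\leq CN(g)^{1-\theta/2}\|\varphi\|_r$. For $\varphi=iS(-s)\Pi_MF(f)$, estimates \eqref{eq:disp} and \eqref{eq:Fr} give $\|\varphi\|_r\leq Cs^{-\theta}N(f)^\nu$. This proves \eqref{eq:H2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
The mass is conserved, so $u(t)\in\cB$ for all $t<\tau^*$. By Lemma \ref{lma:pair2} and Proposition \ref{prop:key},
\begin{equation}\label{eq:shifted}
\sup_{h\geq0}\,\E\int_0^{\tau^*}\|S(-h)u(t)\|_p^q\,dt\leq C.
\end{equation}
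The theorem is the case $h=0$.
\end{proof}

\subsection{From the space-time bound to the kinetic energy}\label{sec:energy}

For $f\in H^1$ write $K(f):=\|\nabla f\|_2^2$, $P(f):=\|f\|_p^p$ and
$$\Phi(f):=\int_0^\infty e^{-2s}P(S(-s)f)\,ds,\qquad
R(f):=\int_0^\infty e^{-2s}\big(F(S(-s)f),\,iS(-s)F(f)\big)\,ds.$$
The second integral converges by \eqref{eq:disp} with $r=p$, since $\theta_0<1$. The deterministic equation conserves $K-\frac{2\mu}pP$. The next lemma gives the substitute for this law, with $P$ replaced by its average $2\Phi$.

\begin{lemma}\label{lma:energy}
On $[0,\tau^*)$,
$$d\Big(K(u)-\frac{4\mu}p\Phi(u)\Big)=-\frac{4\mu}p\big(P(u)-2\Phi(u)\big)\,dW_t-4\mu^2R(u)\,dt.$$
\end{lemma}

\begin{proof}
By \eqref{eq:v},
\begin{equation}\label{eq:dK}
dK(u_M)=2\mu\,(i\nabla\Pi_MF(u),\nabla u_M)\,dt.
\end{equation}
We have $DP(f)[\varphi]=p(F(f),\varphi)$, and an integration by parts gives $\dot P(f)=p(i\nabla F(f),\nabla f)$. Apply Lemma \ref{lma:ito} to the functional $P$, with $k(s)=e^{-2s}$ and $h=0$. The drift terms $P-2\Phi$ and $\frac12(-2P+4\Phi)$ cancel, which leaves
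\begin{equation}\label{eq:dPhi}
d\Phi(u_M)=\big(P(u_M)-2\Phi(u_M)\big)\,dW_t+\frac p2(i\nabla F(u_M),\nabla u_M)\,dt+\mu pR_M\,dt,
\end{equation}
where
$$R_M:=\int_0^\infty e^{-2s}\big(F(S(-s)u_M),\,iS(-s)\Pi_MF(u)\big)\,ds.$$

Let $M\to\infty$ on a compact subinterval of $[0,\tau^*)$. There $u_M\to u$ uniformly in $H^1$. So $K(u_M)$, $P(u_M)$ and $\Phi(u_M)$ converge uniformly, and after localisation the stochastic integrals converge in probability. The integrand of $R_M$ is at most $Ce^{-2s}s^{-\theta_0}\|u\|_{H^1}^{2p-2}$ in absolute value, so $R_M\to R(u)$ boundedly.

For almost every $t$ we have $\nabla u_M\to\nabla u$ in $L^p$. By \eqref{eq:F}, both $\nabla\Pi_MF(u)$ and $\nabla F(u_M)$ then tend weakly to $\nabla F(u)$ in $L^{p'}$. Hence the gradient pairings in \eqref{eq:dK} and \eqref{eq:dPhi} have the same limit. They are dominated by $C\|u\|_p^{2\sigma}\|u\|_{W^{1,p}}^2$, which is locally integrable because $q>2$. They therefore cancel in the limit when we subtract $4\mu/p$ times \eqref{eq:dPhi} from \eqref{eq:dK}.
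\end{proof}

We control the coefficients in Lemma \ref{lma:energy} by
$$G(f):=N(f)+\int_0^\infty e^{-s}s^{-\theta_0}N(S(-s)f)\,ds.$$
This is the only step that uses $\sigma\leq3/d$.

\begin{lemma}\label{lma:coeff}
Suppose $\alpha\leq3$. Let $f\in\cB$ and $\lambda:=(1+K(f))^{1/2}$. Then
$$\Phi(f)\leq C\lambda,\qquad P(f)^2+\Phi(f)^2\leq C\lambda^4G(f),\qquad|R(f)|\leq C\lambda^2G(f).$$
\end{lemma}

\begin{proof}
Put $y(s):=N(S(-s)f)^{1/2}=\|S(-s)f\|_p^{1/\theta_0}$ and $\ell:=\alpha-\theta_0>1$. By \eqref{eq:gn} and \eqref{eq:str},
\begin{equation}\label{eq:y}
y(s)\leq C\lambda\quad\text{and}\quad\int_0^\infty y(s)^2\,ds\leq C.
\end{equation}
Moreover $P(S(-s)f)=y(s)^\alpha$ and $\|F(S(-s)f)\|_{p'}=y(s)^\ell$. Since $e^{-2s}\leq e^{-s}s^{-\theta_0}$,
$$\Phi(f)\leq C\lambda^{\alpha-2}\int_0^\infty e^{-2s}y(s)^2\,ds\leq C\lambda\min\{1,G(f)\}.$$
Also $P(f)^2\leq C\lambda^{2\alpha-2}y(0)^2\leq C\lambda^4G(f)$. This gives the first two claims.

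For the third, \eqref{eq:disp} shows that
$$|R(f)|\leq Cy(0)^\ell\int_0^\infty e^{-2s}s^{-\theta_0}y(s)^\ell\,ds.$$
If $\ell\leq2$, then
$$y(0)^\ell y(s)^\ell\leq C\lambda^{2\ell-2}y(0)y(s)\leq C\lambda^2\big(y(0)^2+y(s)^2\big),$$
and the claim follows by integration. If $\ell>2$, split the integral at $s=\lambda^{-2}$. By \eqref{eq:y} it is at most
$$C\lambda^\ell\lambda^{-2(1-\theta_0)}+C\lambda^{2\theta_0}\lambda^{\ell-2}\int_0^\infty y(s)^2\,ds\leq C\lambda^{\ell+2\theta_0-2}.$$
As $y(0)^\ell\leq C\lambda^{\ell-2}y(0)^2$, we obtain $|R(f)|\leq C\lambda^{2\alpha-4}y(0)^2\leq C\lambda^2G(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the first bound in Lemma \ref{lma:coeff}, we can choose a constant $C_0$ so that the functional $\cH:=C_0+K-\frac{4\mu}p\Phi$ satisfies
\begin{equation}\label{eq:compare}
\tfrac12(1+K)\leq\cH\leq C(1+K)\quad\text{on }\cB.
\end{equation}
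Lemma \ref{lma:energy} and It\=o's formula give $d\log\cH(u)=\eta_t\,dW_t+\zeta_t\,dt$ on $[0,\tau^*)$, where
$$\eta=-\frac{4\mu}p\cdot\frac{P(u)-2\Phi(u)}{\cH(u)},\qquad\zeta=-4\mu^2\frac{R(u)}{\cH(u)}-\frac{\eta^2}2.$$
By Lemma \ref{lma:coeff} and \eqref{eq:compare}, $\eta^2+|\zeta|\leq CG(u)$. The function $e^{-s}s^{-\theta_0}$ is integrable, so \eqref{eq:shifted} and Fubini's theorem give
$$\E\int_0^{\tau^*}G(u(t))\,dt\leq C.$$
Apply Doob's $L^2$ inequality up to the stopping times $\tau_L\wedge L$ and let $L\to\infty$. We obtain
$$\E\sup_{t<\tau^*}\big|\log\cH(u(t))-\log\cH(u_0)\big|\leq2\Big(\E\int_0^{\tau^*}\eta_t^2\,dt\Big)^{1/2}+\E\int_0^{\tau^*}|\zeta_t|\,dt\leq C.$$
By \eqref{eq:compare} and conservation of mass, $u$ is almost surely bounded in $H^1$. Hence $\tau^*=\infty$ and \eqref{eq:log} holds. Theorem \ref{thm:bounded} now shows that $u$ scatters almost surely.
\end{proof}

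\end{document}
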